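\documentclass[10pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage[titletoc]{appendix}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\eps}{\epsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}
\title{\bf A Theta Formula for the Gromov-Witten Classes of Elliptic Curves and Positivity at CM Points}
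\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a closed formula for the Gromov-Witten classes of an elliptic curve, in all genera and with all insertions. It is a theta series of differential forms in the periods of the source curve, and it represents the modular completion of these classes on the moduli space of stable curves. When the K\"ahler parameter is an imaginary quadratic integer, all stationary classes become, up to an explicit sign, sums of Hermitian squares of holomorphic forms, and are therefore nef. We prove that this positivity characterizes the imaginary quadratic integers.
\end{abstract}

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

Mirror symmetry computes the genus zero Gromov-Witten invariants of a Calabi-Yau manifold from periods, and is best stated in the language of Hodge theory \cite{Del}. In higher genus the generating series are predicted to be limits of non-holomorphic functions, which are integrals of differential forms over the moduli space of curves \cite{BCOV}.

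The known results for an elliptic curve $E$ are as follows. Let $t$ be the K\"ahler parameter, a point of the upper half-plane $\mathbf H$, and put $y=\im t$, $q=e^{2\pi\ii t}$. Stable maps of genus $g$ with $n$ point conditions define the stationary class
\[
\mathcal S_{g,n}\in H^{2N}(\Mb_{g,n})[[q]]\,,\qquad N=g+n-1\,.
\]
Okounkov and Pandharipande \cite{OkP} identified its $\psi$-integrals with the coefficients of the Bloch-Okounkov function \cite{BO}. Oberdieck and Pixton \cite{ObP} proved that the class itself is quasimodular. It thus has a completion $\wh{\mathcal S}_{g,n}(t)$, obtained by replacing $E_2$ with $E_2-3/(\pi y)$. On the mirror side, Zhou \cite{Zh1,Zh2} expressed the $\psi$-integrals through a logarithmic Eisenstein-Kronecker form $\omega_n$ on the $n$-th power of $\C/(\Z+\Z t)$. Sheng and Zhou \cite{SZ} realized the Deligne splitting of $[\omega_n]$ by explicit forms. The Gromov-Witten series is read off from the holomorphic limit of the $I^{n,0}$-component.

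This leaves two questions. Are the Gromov-Witten \emph{classes} given by periods, on the level of forms? And what does the Deligne component compute before its holomorphic limit is taken? We answer both, and obtain an arithmetic consequence.
\begin{itemize}
\item We construct closed forms on $\Mb_{g,n}\times E^n$ from the periods of the source curve. They satisfy the gluing axioms as forms (Lemma \ref{lemgluing}), and they represent the completed Gromov-Witten classes with arbitrary insertions (Theorem \ref{thmformula}).
\item At imaginary quadratic integers $t$ the stationary forms are sums of Hermitian squares, up to sign (Proposition \ref{propsquares}). The resulting positivity fails at every other $t$ (Theorem \ref{thmpositivity}).
\item The Deligne component of $[\omega_n]$, with its $1/y$ terms, is the generating series of the integrals of these forms over $M_{g,n}$ (Corollary \ref{corDeligne}).
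\end{itemize}

The stationary case can be stated at once. On a smooth pointed curve choose a symplectic basis $A_a,B_a$ $(1\le a\le g)$ and paths $B_{g+1},\dots,B_N$ from the last marked point to the others. Let $\Pi=(\int_{B_a}\varphi_b)$ be the $N\times g$ matrix of integrals of the normalized holomorphic differentials, and let $\Omega$ be its upper $g\times g$ block.

\begin{thm}[Theorem \ref{thmformula}]\label{thmA}
Let $\Lambda\subset\C$ be a lattice of covolume one. For $m,w\in\Lambda^g$ put $p=m+\bar tw$ and $r=m+tw$. Then
\[
\Big(\frac{-1}{4y^2}\Big)^{N}\sum_{m,w\in\Lambda^g}
\exp\Big(\frac{\pi\ii}{2y}\big(\bar p\cdot\Omega p-r\cdot\bar\Omega\bar r\big)\Big)
\bigwedge_{a=1}^N\frac{\ii}{2}\,(d\Pi\,p)_a\wedge\overline{(d\Pi\,r)_a}
\]
is a well-defined form on $M_{g,n}$. It is integrable, and defines a closed current on $\Mb_{g,n}$ of class $\wh{\mathcal S}_{g,n}(t)$.
\end{thm}

\begin{thm}[Theorem \ref{thmpositivity}]\label{thmB}
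The classes $(-1)^{g+n-1}\wh{\mathcal S}_{g,n}(t)$ are nef for all $g,n$ if and only if $t$ is an imaginary quadratic integer.
\end{thm}

The classes $\mathcal S_{g,n}$ are tautological \cite{Jan}. So every imaginary quadratic order gives a nef tautological class of codimension $g+n-1$ on each $\Mb_{g,n}$.

Several ingredients come from earlier work. The lattice sum is the Narain sum for a two-torus, see \cite{Dij}; it occurs in the higher genus string amplitudes of Ooguri and Vafa \cite{OV}. Over smooth curves our form is of Kudla-Millson type \cite{KM}, built from Mathai-Quillen forms \cite{MQ} as in \cite{Gar18}. Such forms were applied to elliptic subvarieties of abelian varieties in \cite{GLS,GGI}, and their one-variable degenerations were studied in \cite{Gar23}. The new point in Theorem \ref{thmA} is the control of all boundary strata, together with the comparison with the virtual class. The proof also recovers the quasimodularity and the holomorphic anomaly equation, which are due to Oberdieck and Pixton. The lattice decomposition behind Proposition \ref{propsquares} is the one by which Gukov and Vafa \cite{GV} characterize diagonal rational conformal field theories on a torus. To our knowledge, neither direction of Theorem \ref{thmB} was known. We treat elliptic curves only, and make no claim about Calabi-Yau manifolds of higher dimension.

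\subsection*{Structure of the paper}

Section \ref{secprelim} collects facts on Gromov-Witten classes and on periods. Section \ref{sectheta} constructs a family of theta forms depending on a parameter $\eps$. Section \ref{secclasses} computes their classes from the limit $\eps\to0$ and a differential equation in $\eps$. Section \ref{secapp} contains the applications. Two longer proofs are given in Section \ref{secproofs}, and two local lemmas are proved in Appendix \ref{secappendix}.

\subsection*{Notation and conventions}
\begin{itemize}
\item We assume $n\ge1$ and $2g-2+n>0$, and put $N=g+n-1$. Moduli spaces are orbifolds, and cohomology has complex coefficients. A class in $H^{2N}$ is \emph{nef} if it is real and pairs nonnegatively with every subvariety of dimension $N$.
\item We write $E=\C/\Lambda$ with $\Lambda$ of covolume one. Thus $\Lambda$ is self-dual for the pairing $\im(\bar ab)$. The coordinates on $E^n$ are $\zeta_1,\dots,\zeta_n$.
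\item The product $a\cdot b=\sum a_jb_j$ is bilinear, and $Y[a]=\bar a\cdot Ya$. Vectors in $\C^g$ are extended by zero to $\C^N$. For $u\in\C^N$, the vector of its first $g$ components is $u'$.
\item For $N$-tuples of $1$-forms put $\vol(\alpha,\beta)=\bigwedge_{a=1}^N\frac{\ii}{2}\alpha_a\wedge\beta_a$. We set $dd^c=\frac{\ii}{2\pi}\partial\bar\partial$.
\end{itemize}

\section{Preliminaries}\label{secprelim}

\subsection{Gromov-Witten classes and their completions}

Let $\mathrm{st}\times\mathrm{ev}:\Mb_{g,n}(E,d)\to\Mb_{g,n}\times E^n$ be the forgetful and evaluation maps. All insertions are recorded by
\[
\mathcal C_{g,n}=\sum_{d\ge0}q^d\,(\mathrm{st}\times\mathrm{ev})_*[\Mb_{g,n}(E,d)]^{\mathrm{vir}}\in H^{2N}(\Mb_{g,n}\times E^n)[[q]]\,.
\]
Its restriction to $\Mb_{g,n}\times\{0\}$ is $\mathcal S_{g,n}$, which is independent of $E$ by deformation invariance. The stationary invariants are $\langle\tau_{k_1}\cdots\tau_{k_n}\rangle_g=\int\mathcal S_{g,n}\prod_i\psi_i^{k_i}$. By \cite{OkP} and the divisor equation,
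\begin{equation}\label{eqgenusone}
\langle\tau_0^n\rangle_1=-\frac1{24}\Big(q\frac{d}{dq}\Big)^{n-1}E_2\,,\qquad E_2=1-24\sum_{d\ge1}\sigma_1(d)q^d\,.
\end{equation}

An almost holomorphic modular form of weight $k$ is a polynomial in $1/y$, with coefficients holomorphic in $|q|<1$, that transforms with weight $k$ under $\mathrm{SL}_2(\Z)$. Taking the constant term identifies the ring of these forms with $\C[E_2,E_4,E_6]$ \cite{KZ}. The inverse map $f\mapsto\wh f$ is the \emph{completion}. It replaces $E_2$ with $\wh E_2=E_2-3/(\pi y)$. It turns $q\,d/dq$ into the operator $\mathfrak d$ that acts in weight $k$ as $\frac1{2\pi\ii}\partial_t-\frac k{4\pi y}$ \cite[Section 5]{Zag}.

\subsection{Periods}

\begin{dfn}
A \emph{marking} of a smooth pointed curve $(C,x)$ is a basis $A_1,\dots,A_g,B_1,\dots,B_N$ of $H_1(C,x;\Z)$ in which the $A_a,B_a$ with $a\le g$ form a symplectic basis of $H_1(C,\Z)$. Let $\varphi_b$ be the holomorphic differentials with $\int_{A_a}\varphi_b=\delta_{ab}$. Put $\Pi_{ab}=\int_{B_a}\varphi_b$, let $\Omega$ be the upper $g\times g$ block of $\Pi$, and let $Y=\im\Omega$.
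\end{dfn}

Let $V\to\Mb_{g,n}$ be the bundle with fiber $H^1(C,\mathcal O(-\sum x_i))$. For smooth $C$ this is $H^1(C,x;\C)/F^1$; let $\sigma$ be the projection. A marking gives coordinates $u\in\C^N$ on $V$ in which
\begin{equation}\label{eqsigma}
\sigma(\gamma)=\Pi\,\gamma(A)-\gamma(B)\,,\qquad\gamma\in H^1(C,x;\C)\,.
\end{equation}
The components $u'$ are coordinates on the quotient $\mathbb E^\vee=H^1(C,\mathcal O)$, the dual of the Hodge bundle. We identify $\C^n/\C$ with the subbundle $\{u'=0\}$ by $u_a=\zeta(\partial B_a)$. Up to sign this is the coboundary map, so it is independent of the marking. Put
\[
\nu_i=\partial u/\partial\zeta_i\in\Z^N\,,\qquad X=V/(\Lambda^n/\Lambda)\,,\qquad j:\Mb_{g,n}\times E^n\to X\,,
\]
where $j$ is induced by this identification. The torus $T=E^n/E$ acts on $X$ with quotient $\mathbb E^\vee$.

Let $\Delta$ be a small polydisc chart centered at a stable curve, with a smoothing coordinate $z_e$ for each node $e$. A marking of a nearby smooth curve is \emph{adapted} if the vanishing cycles have intersection number zero with $A_1,\dots,A_g$. Such markings exist, because the vanishing cycles are disjoint. Let $\nu_e\in\Z^N$ be the vector of intersection numbers of the vanishing cycle of $e$ with $B_1,\dots,B_N$.

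\begin{lem}\label{lemperiods}
For an adapted marking on a small chart $\Delta$, the following hold.
\begin{enumerate}[i).]
\item The coordinates $u$ extend to a trivialization of $V$ over $\Delta$.
\item The matrix $\Pi-\sum_e\frac{\log z_e}{2\pi\ii}\,\nu_e(\nu_e')^{T}$ is holomorphic on $\Delta$, and for some $c>0$
\[
Y[a]\ge c\,|a|^2+c\sum_e|\nu_e\cdot a|^2\log|z_e|^{-1}\,,\qquad a\in\C^g\,.
\]
\item There are a section $h$ of $V\otimes\bar V$ over $M_{g,n}$ and smooth forms $\Psi_i$ on $\Mb_{g,n}$ representing $\psi_i$, independent of the chart, with the following property. On $\Delta$ the matrix of $h$ is real symmetric, its first $g$ columns are $\im\Pi$, and
\[
h=-\frac1{4\pi}\sum_e\log|z_e|^2\,\nu_e\nu_e^T+h_0\,,\qquad h_0\text{ smooth on }\Delta\,,\qquad dd^ch_0=\frac1{4\pi}\sum_{i=1}^n\Psi_i\,\nu_i\nu_i^T\,.
\]
\end{enumerate}
\end{lem}
\begin{proof}
See Appendix \ref{secappendix}.
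\end{proof}

\subsection{A smooth structure along the boundary}

Our forms involve non-integral powers of $|z_e|$. They become smooth after a change of smooth structure, which is a variant of the exponential gluing profile of \cite{HWZ}.

\begin{lem}\label{lemflat}
Let $M$ be a complex orbifold with a normal crossing divisor, given locally by $\prod_ez_e=0$. Replace each $z_e$ by the coordinate $s_e$ with $z_e=s_e\exp(-1/|s_e|^2)$. These charts define a smooth orbifold $M^\flat$, and the identity $M^\flat\to M$ is a smooth homeomorphism.
\end{lem}
\begin{proof}
See Appendix \ref{secappendix}.
\end{proof}

The map $j$ and the gluing maps are smooth for these structures. A closed smooth form on $M^\flat$ is locally integrable on $M$, and defines a closed current there with the same cohomology class.

\section{Theta forms}\label{sectheta}

\subsection{Definition}

\begin{dfn}\label{dfntheta}
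Let $0<\eps\le1/y$. For $m,w\in\Lambda^g$ put $\xi=m+tw$, $\wt\xi=\bar m+t\bar w$, and
\begin{gather*}
f=u-\Pi\Big(w-\frac{\eps}{2\ii}\xi\Big)\,,\qquad
\wt f=\bar u-\bar\Pi\Big(\bar w-\frac{\eps}{2\ii}\wt\xi\Big)\,,\qquad
S=\pi(\xi\cdot\wt f-\wt\xi\cdot f)\,,\\
\alpha^\eps_{m,w}=e^S\vol(df,d\wt f)\,,\qquad
\wt\Theta^\eps=\sum_{m,w\in\Lambda^g}\alpha^\eps_{m,w}\,,\qquad
\Theta^\eps_{g,n}=j^*\wt\Theta^\eps\,.
\end{gather*}
Here $t$ and $\eps$ are constants. The \emph{theta form} is $\Theta_{g,n}=\Theta_{g,n}^{1/y}$.
\end{dfn}

Each $\alpha^\eps_{m,w}$ has type $(N,N)$. It is closed, since $dS$ is a combination of the $df_a$ and $d\wt f_a$. With $m_*=m+(\re t)w$, expanding gives
\begin{align}
S&=\pi(\xi\cdot\bar u-\wt\xi\cdot u)+\pi(\wt\xi\cdot\Omega w-\xi\cdot\bar\Omega\bar w)-\pi\eps\,\wt\xi\cdot Y\xi\,,\label{eqS}\\
\re S&=2\pi y\im(\bar w\cdot u)-\pi y(2-\eps y)\,Y[w]-\pi\eps\,Y[m_*]\,.\label{eqReS}
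\end{align}
So the series converges over smooth curves. For $\eps=1/y$, with $p=m+\bar tw$, $r=m+tw$ and $u_a=\zeta(\partial B_a)$, it reads
\begin{equation}\label{eqtheta}
\Theta_{g,n}=\sum_{m,w}\exp\Big(\frac{\pi\ii}{2y}\big(\bar p\cdot\Omega p-r\cdot\bar\Omega\bar r\big)\Big)
\vol\Big(du-\frac{\ii}{2y}d\Pi\,p\,,\ d\bar u-\frac{\ii}{2y}d\bar\Pi\,\bar r\Big)\,.
\end{equation}
The restriction of \eqref{eqtheta} to $\zeta=0$ is the form in Theorem \ref{thmA}.

\subsection{Independence of the marking}

A class in $H^1(C,\Lambda)$ is given by its $A$-periods $w\in\Lambda^g$ and its $B$-periods $w'\in\Lambda^g$. The continuous maps $C\to E$ in this class have degree $\deg(w,w')=\im(\bar w\cdot w')$.

\begin{lem}\label{lemmarking}
The form $\wt\Theta^\eps$ is independent of the marking.
\end{lem}
\begin{proof}
Consider the $T$-invariant form
\[
U=\int_{\C^g}e^{\pi(\xi\cdot\bar u-\bar\xi\cdot u)-\pi\eps Y[\xi]}
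\vol\Big(du+\frac{\eps}{2\ii}d\Pi\,\xi\,,\ d\bar u+\frac{\eps}{2\ii}d\bar\Pi\,\bar\xi\Big)\,d\xi\,,
\]
where $d\xi$ is Lebesgue measure. We first show that $U$ is intrinsic. Shift the contour by $\xi=\eta-(\eps Y)^{-1}u'$ and $\bar\xi=\bar\eta+(\eps Y)^{-1}\bar u'$. With $\nabla u=du-\frac1{2\ii}d\Pi\,Y^{-1}u'$ this gives
\[
U=e^{-\pi Y^{-1}[u']/\eps}\int_{\C^g}e^{-\pi\eps Y[\eta]}
\vol\Big(\nabla u+\frac{\eps}{2\ii}d\Pi\,\eta\,,\ \overline{\nabla u}+\frac{\eps}{2\ii}d\bar\Pi\,\bar\eta\Big)\,d\eta\,.
\]
Here $Y[\eta]$ and $Y^{-1}[u']$ are the squared Hodge norms of $\varphi=\sum\eta_b\varphi_b$ and of $u'\in\mathbb E^\vee$. Let $\gamma$ be the lift of $u$ to the summand $I^{0,1}\oplus I^{0,0}=\overline{F^1}\oplus W_0$ of the Deligne splitting of $H^1(C,x;\C)$. Its $A$-periods are $Y^{-1}u'/2\ii$. By \eqref{eqsigma}, the Gauss-Manin connection satisfies
\[
\sigma(\nabla^{\mathrm{GM}}\gamma)=\nabla u\,,\qquad\sigma(\nabla^{\mathrm{GM}}\varphi)=-d\Pi\,\eta\,.
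\]
So both are intrinsic $V$-valued forms. A change of marking acts on $u'$ and on $\eta$ by mutually dual matrices, and on $\{u'=0\}$ through $\mathrm{GL}_{n-1}(\Z)$. It therefore multiplies $\vol$ and $d\eta$ by inverse factors. Hence $U$ is intrinsic.

We claim that
\begin{equation}\label{eqlagrangian}
\wt\Theta^\eps=\sum_{(w,w')\in H^1(C,\Lambda)}q^{\deg(w,w')}\,U(u-\Pi w+w')\,,
\end{equation}
where the summand is the pull-back of $U$ by the indicated translation. The right side is intrinsic once it converges absolutely. For $s=\Omega w-w'$ we have $\deg(w,w')=Y[w]-\im(\bar w\cdot s)$. For bounded $u$, the quadratic part of the exponent is therefore at most $-\pi y(2\|w\|^2-2\|w\|\|s\|+\|s\|^2)$, where $\|w\|^2=Y[w]$ and $\|s\|^2=Y^{-1}[s]$. This is negative definite.

To prove \eqref{eqlagrangian}, fix $w$. We have $q^{\deg(w,w')}=e^{\pi t(\bar w\cdot w'-w\cdot\bar w')}$, and $w'$ enters the integrand of $U$ only through $e^{\pi(\xi\cdot\bar w'-\bar\xi\cdot w')}$. For real $t$, Poisson summation in $w'$ replaces the integral by the sum over $\xi\in tw+\Lambda^g$. This sum is $\sum_m\alpha^\eps_{m,w}$. For fixed $w$ and $\eps$, both sums are entire functions of $t$. The claim follows.
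\end{proof}

\subsection{Behavior along the boundary}

In an adapted chart put $w_e=\nu_e\cdot w$ and $m_e=\nu_e\cdot m$. Call the node $e$ \emph{active} for $(m,w)$ if $(m_e,w_e)\ne(0,0)$.

\begin{prop}\label{propsmooth}
The form $\wt\Theta^\eps$ extends to a closed smooth form on $X^\flat$, depending smoothly on $\eps$. Along $z_e=0$, the terms for which $e$ is active vanish.
\end{prop}
\begin{proof}
By Lemma \ref{lemperiods} (ii), the term $\alpha^\eps_{m,w}$ equals
\begin{equation}\label{eqterm}
\prod_{e\text{ active}}z_e^{a_e}\bar z_e^{\,b_e}\cdot\Big(\text{a polynomial in }\frac{dz_e}{z_e},\frac{d\bar z_e}{\bar z_e}\ (e\text{ active})\text{ with smooth forms as coefficients}\Big)\,.
\end{equation}
From \eqref{eqS} we get $a_e-b_e=\im(\bar m_ew_e)\in\Z$, so the term is single-valued. From \eqref{eqReS} we get $\re(a_e+b_e)>0$. Moreover, when $u$ and $\eps$ range over compact sets,
\begin{equation}\label{eqbound}
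|e^S|\le C\,e^{-c(|m|^2+|w|^2)}\prod_{e\text{ active}}|z_e|^{c}\,,
\end{equation}
with $c,C>0$ independent of $m$ and $w$. In the coordinates $s_e$, every logarithmic differential and every derivative costs at most a polynomial in $|m|+|w|$ and negative powers of $|s_e|$ for active $e$. The right side of \eqref{eqbound} absorbs both. So the series converges in $C^\infty$ on $X^\flat$.
\end{proof}

Let $\cc_a,\bar\cc_a$ be the contractions with $\partial/\partial u_a$, $\partial/\partial\bar u_a$. For a real symmetric matrix $H$ and a real vector $\nu$, put
\[
K_H=-2\ii\sum_{a,b}H_{ab}\,\bar\cc_b\cc_a\,,\qquad K_\nu=K_{\nu\nu^T}\,.
\]
If $\pm\nu$ is the $a$-th basis vector, then $K_\nu$ deletes the $a$-th factor of $\vol(df,d\wt f)$. The section $\pm\nu_e$ of $V$ is the image under $\sigma$ of the class dual to the vanishing cycle. Hence $K_{\nu_e}$ is independent of the adapted marking.

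Let $\iota_\Gamma:\Mb_\Gamma\to\Mb_{g,n}$ run over the gluing map from $\Mb_{g-1,n+2}$ and the gluing maps from $\Mb_{g_1,I_1\sqcup\bullet}\times\Mb_{g_2,I_2\sqcup\bullet}$, the latter indexed by ordered stable splittings. Let $\Theta^\eps_\Gamma$ be the theta form, or the product of the two theta forms, on $\Mb_\Gamma\times E^{n+2}$. We write $\int_{E^2}$ for integration over the copies of $E$ attached to the glued points. Let $\delta_E$ be the invariant form on this $E^2$ representing the diagonal.

\begin{lem}\label{lemgluing}
If $e$ is the node created by $\iota_\Gamma$, then
\[
\iota_\Gamma^*\,\Theta^\eps_{g,n}=\int_{E^2}\Theta^\eps_\Gamma\wedge\delta_E\,,\qquad
\iota_\Gamma^*\,j^*K_{\nu_e}\wt\Theta^\eps=\int_{E^2}\Theta^\eps_\Gamma\,.
\]
\end{lem}
\begin{proof}
By continuity we may assume that $e$ is the only node.

Suppose $e$ is nonseparating. Choose the marking so that $A_g$ is the vanishing cycle and $\pm\nu_e$ is the $g$-th basis vector. Only the terms with $m_g=w_g=0$ survive on $z_e=0$. They involve the first $g-1$ columns of $\Pi$, which become periods of the normalization. There $B_g$ is a path between the two glued points. Adding a path from one of these points to $x_n$ gives a marking of the normalization. Integration over $E^2$ deletes the factors of $\vol$ that belong to these two paths, which gives the second identity. With $\delta_E$ inserted, it deletes the added factor and sets $d\zeta(\partial B_g)=0$, which gives the first.

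Suppose $e$ is separating and $I_1,I_2\ne\varnothing$. Choose the marking so that $B_N$ crosses the vanishing cycle once and each other basis element lies on one side. All terms survive, and $\Omega$ becomes block diagonal. The path $B_N$ breaks into two paths, which complete markings of the two components. Integration over $E^2$ deletes their two factors. With $\delta_E$ inserted, it replaces them by the factor of $B_N$.

Finally suppose $I_1=\varnothing$. Then $\nu_e=0$, and $\Theta^\eps_{g_1,1}$ contains no $d\zeta$, so both sides of the second identity vanish. In the first identity, integration against $\delta_E$ deletes the factor of the path from $x_n$ to the node.
\end{proof}

\section{Cohomology classes of theta forms}\label{secclasses}

\subsection{Dependence on the parameter}

\begin{prop}\label{proplimit}
The series $\mathcal C_{g,n}$ converges for $|q|<1$, and $\lim_{\eps\to0}[\Theta^\eps_{g,n}]=\mathcal C_{g,n}$.
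\end{prop}
\begin{proof}
See Section \ref{secprooflimit}.
\end{proof}

Let $\mathsf I_i$ denote integration over the $i$-th factor of $E^n$, followed by pull-back to $E^n$.

\begin{prop}\label{propODE}
For fixed $t$ one has
\begin{equation}\label{eqODE}
\frac{\partial}{\partial\eps}[\Theta^\eps_{g,n}]
=\frac1{8\pi}\sum_\Gamma\iota_{\Gamma*}\int_{E^2}[\Theta^\eps_\Gamma]-\frac1{4\pi}\sum_{i=1}^n\psi_i\cdot\mathsf I_i[\Theta^\eps_{g,n}]\,.
\end{equation}
\end{prop}
\begin{proof}
We use a double transgression formula in the style of \cite{BGS}. Work over smooth curves in an adapted chart, and let $\alpha=\alpha^\eps_{m,w}$. This form is killed by $\partial$ and $\bar\partial$. Its Lie derivatives along $\partial/\partial u_a$ and $\partial/\partial\bar u_b$ are $-\pi\wt\xi_a\alpha$ and $\pi\xi_b\alpha$. Cartan's formula gives
\[
\bar\partial(\bar\cc_b\cc_a\alpha)=\pi\xi_b\,\cc_a\alpha\,,\qquad
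\partial(\bar\cc_b\cc_a\alpha)=\pi\wt\xi_a\,\bar\cc_b\alpha\,,\qquad
\partial\bar\partial(\bar\cc_b\cc_a\alpha)=-\pi^2\wt\xi_a\xi_b\,\alpha\,.
\]
With $h$ as in Lemma \ref{lemperiods} (iii), the Leibniz rule yields
\[
dd^c(K_h\alpha)=\frac1{4\pi}\sum_i\Psi_i\wedge K_{\nu_i}\alpha
+\sum_a(\partial h\,\xi)_a\wedge\cc_a\alpha-\sum_b(\bar\partial h\,\wt\xi)_b\wedge\bar\cc_b\alpha-\pi(\wt\xi\cdot Y\xi)\,\alpha\,.
\]
The first $g$ columns of $h$ are $\im\Pi$. Hence $\partial h\,\xi=\partial_\eps\,df$ and $-\bar\partial h\,\wt\xi=\partial_\eps\,d\wt f$. Also $-\pi\,\wt\xi\cdot Y\xi=\partial_\eps S$. So the last three terms add up to $\partial_\eps\alpha$.

Now pull back by $j$ and regard these forms as currents on $\Delta\times E^n$. In an active variable $z_e$ the factors in \eqref{eqterm} produce no residue, even when multiplied by $\log|z_e|^2$, because $\re(a_e+b_e)>0$. In an inactive variable $\alpha$ is smooth, and the Poincar\'e-Lelong formula applies to the term $-\frac1{4\pi}\log|z_e|^2\,K_{\nu_e}\alpha$ of $K_h\alpha$. Omitting $j^*$, we obtain the identity of currents
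\[
\partial_\eps\alpha=dd^c(K_h\alpha)+\frac1{4\pi}\sum_e\delta_{\{z_e=0\}}\wedge K_{\nu_e}\alpha-\frac1{4\pi}\sum_i\Psi_i\wedge K_{\nu_i}\alpha\,,
\]
where the term of an active $e$ is zero. By \eqref{eqbound} we may sum over $m$ and $w$. The form $K_h\wt\Theta^\eps$ is globally defined, so the first term becomes exact. The maps $\iota_\Gamma$ together cover every branch of the boundary twice, so Lemma \ref{lemgluing} identifies the second term. For the third, $j^*K_{\nu_i}\wt\Theta^\eps=\mathsf I_i\Theta^\eps_{g,n}$ by translation invariance.
\end{proof}

\subsection{The theta formula}

\begin{thm}\label{thmformula}
For every $t\in\mathbf H$ one has
\[
[\Theta_{g,n}]=\wh{\mathcal C}_{g,n}(t)\quad\text{in}\quad H^{2N}(\Mb_{g,n}\times E^n)\,.
\]
The component in $H^k(\Mb_{g,n})\otimes H^{2N-k}(E^n)$ has weight $k$. In particular $[\Theta_{g,n}|_{\zeta=0}]=\wh{\mathcal S}_{g,n}(t)$.
\end{thm}
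\begin{proof}
Equation \eqref{eqODE} expresses the derivative of the component of degree $k$ on $\Mb_{g,n}$ through components of total degree $k-2$. We use induction on $k$, for all $g,n$ at once, with Proposition \ref{proplimit} as the initial condition. It shows that this component of $[\Theta^\eps_{g,n}]$ is a polynomial in $\eps$ of degree at most $k/2$. The coefficients are holomorphic in $|q|<1$, and the constant term is the corresponding component of $\mathcal C_{g,n}$.

It remains to prove modularity for $\eps=1/y$. In \eqref{eqtheta} replace $t$ by $(at+b)/(ct+d)$, and take $(dm+bw,\,cm+aw)$ as the new summation variables. The effect is
\[
r\mapsto\frac r{ct+d}\,,\qquad p\mapsto\frac p{c\bar t+d}\,,\qquad y\mapsto\frac y{|ct+d|^2}\,.
\]
The exponential is unchanged, while $p/y$ and $\bar r/y$ are multiplied by $ct+d$. The component of degree $k$ on $M_{g,n}$ is therefore multiplied by $(ct+d)^k$.
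\end{proof}

\begin{rem}
The completion of $C_2=-E_2/24$ is $C_2+1/(8\pi y)$. So \eqref{eqODE} becomes the holomorphic anomaly equation of \cite[Theorem 3]{ObP}, with the same constants. The proof in \cite{ObP} degenerates $E$ and uses the polynomiality of the double ramification cycle.
\end{rem}

\section{Application: complex multiplication and positivity}\label{secapp}

\subsection{Sums of squares}

In this subsection $t$ is an imaginary quadratic integer. The order $\mathfrak o=\Z[t]$ has discriminant $-D$, where $D=4y^2$. For $\mu\in(\mathfrak o/\sqrt{-D}\,\mathfrak o)^g$ and a given marking, define the holomorphic $N$-form
\[
\vartheta_\mu=\sum_{\lambda\in\mathfrak o^g,\ \lambda\equiv\mu}e^{2\pi\ii\,\bar\lambda\cdot\Omega\lambda/D}\,(d\Pi\,\lambda)_1\wedge\cdots\wedge(d\Pi\,\lambda)_N\,.
\]
For $n=1$ these are singular Siegel modular forms of the kind studied in \cite{Wei}.

\begin{prop}\label{propsquares}
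Take $\Lambda=\mathfrak o/\sqrt y$.
\begin{enumerate}[i).]
\item One has
\[
(-1)^N\,\Theta_{g,n}|_{\zeta=0}=D^{-3N/2}\sum_\mu\ii^{N^2}\vartheta_\mu\wedge\overline{\vartheta_\mu}\,.
\]
\item The class $(-1)^N\wh{\mathcal S}_{g,n}(t)$ is nef. It is nonzero if $g\ge1$ and $D>4$.
\end{enumerate}
\end{prop}
\begin{proof}
\begin{enumerate}[i).]
\item The lattice $\Lambda$ is stable under $t$ and $\bar t$, and $r-p=\sqrt{-D}\,w$. So $(m,w)\mapsto(\sqrt y\,p,\sqrt y\,r)$ is a bijection onto the pairs in $\mathfrak o^g\times\mathfrak o^g$ that are congruent modulo $\sqrt{-D}$. Substitute this in \eqref{eqtheta}, and use $8y^3=D^{3/2}$.
\item In an adapted chart, the term of $\lambda$ contains the factor $(z_e^{1/D})^{|\nu_e\cdot\lambda|^2}$. It involves $dz_e/z_e$ only when the integer $|\nu_e\cdot\lambda|^2$ is positive. So $\vartheta_\mu$ is holomorphic in the coordinates $z_e^{1/D}$. These coordinates define a second complex orbifold with the same underlying space as $\Mb_{g,n}$. On it the form in (i) is smooth and closed. Its class is still $(-1)^N\wh{\mathcal S}_{g,n}(t)$, because in both structures the pairing with a closed smooth form on $\Mb_{g,n}$ is the integral over $M_{g,n}$. By (i), its integral over any $N$-dimensional subvariety is nonnegative.

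The class is nonzero as soon as some $\vartheta_\mu\ne0$, as one sees by pairing with a power of a Fubini-Study form. Take $\mu=(1,0,\dots,0)$, and restrict to the irreducible curves on which $A_2,\dots,A_g$ are pinched. We get
\[
\sum_{\lambda\in\mathfrak o,\ \lambda\equiv1}\lambda^Ne^{2\pi\ii|\lambda|^2\Omega_{11}/D}\;d\Pi_{11}\wedge\cdots\wedge d\Pi_{N1}\,.
\]
The $\Pi_{a1}$ are the modulus of the elliptic normalization and $N-1$ independent differences of points on it, so their differentials are independent. For $D>4$ the only summand with $|\lambda|\le1$ is $\lambda=1$. So the restriction is nonzero.\qedhere
\end{enumerate}
\end{proof}

\begin{ex}
Let $g=n=1$ and $t=\sqrt{-2}$. Put $\theta_k=\sum_{b\equiv k\,(2)}e^{\pi\ii b^2\Omega/2}$. The nonzero forms $\vartheta_\mu$ are $\pm\eta^3\theta_0\,d\Omega$ and $\pm\eta^3\theta_1\,d\Omega$, where $\eta$ is the Dedekind function. With $\mathcal F$ the standard fundamental domain and $dA$ the Euclidean area, we obtain
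\[
\frac{\wh E_2(\sqrt{-2})}{24}=\frac1{8\sqrt2}\int_{\mathcal F}|\eta|^6\big(|\theta_0|^2+|\theta_1|^2\big)\,dA\,.
\]
Both sides are approximately $0.0134$.
\end{ex}

\subsection{Characterization of imaginary quadratic integers}

\begin{prop}\label{propconverse}
Let $t\in\mathbf H$. If $(-1)^n\wh{\langle\tau_0^n\rangle}_1(t)$ is real and nonnegative for all $n\ge1$, then $t+\bar t$ and $t\bar t$ are integers.
\end{prop}
\begin{proof}
See Section \ref{secproofconverse}.
\end{proof}

\begin{thm}\label{thmpositivity}
For $t\in\mathbf H$ the following are equivalent.
\begin{enumerate}[i).]
\item The number $t$ is an imaginary quadratic integer.
\item The class $(-1)^{g+n-1}\wh{\mathcal S}_{g,n}(t)$ is nef for all $g,n$.
\item The completion of $(-1)^{g+n-1}\langle\tau_{k_1}\cdots\tau_{k_n}\rangle_g$ is real and nonnegative at $t$, for all $g,n$ and $k_1,\dots,k_n$.
\end{enumerate}
\end{thm}
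\begin{proof}
Proposition \ref{propsquares} gives (i)$\Rightarrow$(ii). The $\psi_i$ are nef divisors, so any monomial in them is a limit of effective classes. This gives (ii)$\Rightarrow$(iii). Proposition \ref{propconverse} gives (iii)$\Rightarrow$(i).
\end{proof}

\subsection{The Deligne component of the Eisenstein-Kronecker form}

We first state the results that we use. Let $\theta$ be the odd theta function of $\C/(\Z+\Z t)$ with $\theta'(0)=1$. Define functions $\wh e_k$ and $\wh T_n$ by
\[
e^{\pi c(v-\bar v)/y}\,\frac{\theta(v+c)}{\theta(v)\theta(c)}=\sum_{k\ge0}\wh e_k(v)\,c^{k-1}\,,\qquad
\wh T_n=\sum_{l=1}^n\sum_{P}\prod_{I\in P}(|I|-1)!\;\wh e_{|I|}\Big(\sum_{i\in I}v_i\Big)\,,
\]
where $P$ runs over the partitions of $\{1,\dots,n\}\setminus\{l\}$. Define $T_n$ in the same way without the exponential factor. The form $\omega_n$ of \cite[Section 5]{SZ} depends on parameters $v_1,\dots,v_n$. It is shown there that the $I^{n,0}$-component of its class is $\wh T_n$ times the standard holomorphic volume form. By \cite{BO,OkP,Zh2},
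\begin{equation}\label{eqBO}
\frac{T_n}{\theta(v_1+\dots+v_n)}=\sum_P\prod_{I\in P}G_{|I|}(v_I)\,,\qquad
G_n=\frac{\delta_{n,1}}{v_1}+\sum_{g\ge1}\sum_{k_i\ge0}(2\pi\ii)^{2N}\langle\tau_{k_1}\cdots\tau_{k_n}\rangle_g\prod_iv_i^{k_i+1}\,,
\end{equation}
where now $P$ runs over the partitions of $\{1,\dots,n\}$. The function $\wh T_n$ is a polynomial in the $\bar v_i$ with coefficients meromorphic in the $v_i$, so we may set $\bar v=0$.

\begin{cor}\label{corDeligne}
For every $t\in\mathbf H$ there is an identity of formal Laurent series
\[
e^{-\pi(\sum v_i)^2/2y}\,\frac{\wh T_n|_{\bar v=0}}{\theta(\sum v_i)}=\sum_P\prod_{I\in P}\wh G_{|I|}(v_I)\,,
\]
where
\[
\wh G_n=\frac{\delta_{n,1}}{v_1}+\sum_{g\ge1}(2\pi\ii)^{2N}\int_{M_{g,n}}\Theta_{g,n}|_{\zeta=0}\wedge\prod_{i=1}^n\frac{v_i}{1-v_i\Psi_i}\,.
\]
The integrals converge absolutely. All coefficients of all $\wh G_n$ are nonnegative if and only if $t$ is an imaginary quadratic integer.
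\end{cor}
\begin{proof}
One has $\theta(v)=v\exp(-\pi^2E_2v^2/6+\cdots)$, where the omitted terms have modular coefficients. So completion multiplies $\theta(v)$ by $e^{\pi v^2/2y}$, and hence sends $T_n$ to $\wh T_n|_{\bar v=0}$. Apply the completion, which is a ring homomorphism, to \eqref{eqBO}. Then use Theorems \ref{thmformula} and \ref{thmpositivity}.
\end{proof}

\section{Proofs of Proposition \ref{proplimit} and Proposition \ref{propconverse}}\label{secproofs}

\subsection{Proof of Proposition \ref{proplimit}}\label{secprooflimit}

We realize the Gromov-Witten classes by analytic cycles in $X$, and show that $\wt\Theta^\eps$ tends to these cycles.

\subsubsection{The virtual class}

Let $\varpi$ be the universal curve over $\Mb_{g,n}$, and let $\mathcal L$ be the \'etal\'e space of $R^1\varpi_*\Lambda$; compare the extended locus of Hodge classes of \cite{Sch}. In an adapted chart, a point of $\mathcal L$ over $b\in\Delta$ is a pair $(w,w')$ with $w_e=0$ whenever $z_e(b)=0$. Two sections over a connected open set that agree at one point agree on the connected dense locus of smooth curves, hence everywhere. So $\mathcal L$ is Hausdorff, and it is a complex orbifold \'etale over $\Mb_{g,n}$.

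Let $\mathcal L_d$ be the open and closed part of degree $d\in\Z$. Lifting a class to relative cohomology defines a map
\[
\sigma:\mathcal L_d\to X\,,\qquad(w,w')\mapsto\Pi w-w'\,.
\]
It is holomorphic by Lemma \ref{lemperiods}.

\begin{lem}\label{lemvirtual}
The map $\sigma:\mathcal L_d\to X$ is proper, and $j^*\sigma_*[\mathcal L_d]$ is the coefficient of $q^d$ in $\mathcal C_{g,n}$.
\end{lem}
\begin{proof}
Take a sequence in $\mathcal L_d$ whose image converges, and center the chart at the limit curve. The vectors $u'=\Omega w-w'$ are bounded, and
\begin{equation}\label{eqdegree}
d=Y[w]-\im(\bar w\cdot u')\,.
\end{equation}
By Lemma \ref{lemperiods} (ii), $w$ is bounded, so we may assume it is constant. The same inequality then forces $w_e=0$ for every node $e$ of the limit curve. Hence $\Omega w$ is holomorphic on $\Delta$, and $w'$ is bounded. A subsequence thus lies on a single section of $\mathcal L$ over $\Delta$, and converges.

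Let $Z_d\subset\mathcal L_d$ be the zero scheme of the section $u'$ of $\mathbb E^\vee$. For a family of curves over any analytic base, the sequence $0\to\Lambda\to\mathcal O\to\mathrm{Hol}(-,E)\to0$ identifies maps to $E$, modulo translation, with the kernel of $R^1\varpi_*\Lambda\to R^1\varpi_*\mathcal O$. A map to $E$ contracts all rational components, so it is stable exactly when its source is. For a map $F$ with $dF=\sum w_b\varphi_b$ we have $(\Pi w)_a\equiv F(\partial B_a)$ modulo $\Lambda$. Therefore
\[
\Mb_{g,n}(E,d)=\mathcal L_d\times_X(\Mb_{g,n}\times E^n)\cong Z_d\times E\,,
\]
and the second projection of the fiber product is $\mathrm{st}\times\mathrm{ev}$. It follows that $j^*\sigma_*[\mathcal L_d]$ is the push-forward of $e_{\mathrm{loc}}\times[E]$, where $e_{\mathrm{loc}}\in H_*(Z_d)$ is the localized Euler class of $u'$.

Let $\mathfrak C$ be the normal cone of $Z_d$ in $\mathcal L_d$, that is, the normal cone of the unramified morphism $Z_d\to\Mb_{g,n}$. By deformation to the normal cone, $e_{\mathrm{loc}}$ is the intersection of $\mathfrak C\subset\mathbb E^\vee$ with the zero section \cite[Sections 14.1 and 19.2]{Ful}. The virtual class is defined by the relative obstruction theory $R\varpi_*F^*T_E=\mathcal O\oplus\mathbb E^\vee[-1]$ \cite{Beh}. So it is also the product of $[E]$ with the intersection of an embedded copy of $\mathfrak C$ and the zero section of $\mathbb E^\vee$. Such an intersection does not depend on the embedding: it is the part of $c(\mathbb E^\vee)\cap s(\mathfrak C)$ of the expected dimension \cite[Example 4.1.8]{Ful}. For $d<0$ the space $Z_d$ is empty and the class is zero.
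\end{proof}

\subsubsection{The limit}

We claim that every $T$-invariant smooth form $\phi$ on $X$ with compact support satisfies
\begin{equation}\label{eqlimit}
\lim_{\eps\to0}\int_X\wt\Theta^\eps\wedge\phi=\sum_{d\in\Z}q^d\int_{\mathcal L_d}\sigma^*\phi\,,
\end{equation}
with absolute convergence on the right. Every class in $H^*_c(X)$ has a $T$-invariant representative. So \eqref{eqlimit} gives $[\wt\Theta^\eps]\to\sum_dq^d\sigma_*[\mathcal L_d]$, and Proposition \ref{proplimit} follows from Lemma \ref{lemvirtual}.

By a partition of unity on $\Mb_{g,n}$, we may assume that $\phi$ is supported over an adapted chart. Write
\[
\alpha^\eps_{m,w}=e^{2\pi\ii\im(m_*\cdot\bar u)}\,e^{2\pi y\im(\bar w\cdot u)}\,\chi^\eps_{m,w}\,,
\]
where we now allow $\eps=0$. The coefficients of $\chi^\eps_{m,w}$ are functions on $\Delta$. In $df$ and $d\wt f$, the forms $dz_e/z_e$ and $d\bar z_e/\bar z_e$ occur with coefficients $O(|w_e|+\eps|m_e|)$. By \eqref{eqReS} and Lemma \ref{lemperiods} (ii), the coefficients of $\chi^\eps_{m,w}$ are therefore bounded by
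\[
C(1+|m|+|w|)^{2N}e^{-c|w|^2}\prod_e|z_e|^{c(|w_e|^2+\eps|\nu_e\cdot m_*|^2)}\Big(1+\frac{|w_e|+\eps|m_e|}{|z_e|}\Big)^2\,,
\]
with $c,C>0$ independent of $\eps\in[0,1/y]$. If $w_e\ne0$, the $e$-th factor has an integrable majorant that is independent of $\eps$. If $w_e=0$, then $\nu_e\cdot m_*=m_e$. The singular parts of the factor are then bounded by $2\eps|m_e|/|z_e|$ and $\eps^2|m_e|^2|z_e|^{c\eps|m_e|^2-2}$, whose integrals are $O(\eps|m_e|)$ and $O(\eps)$. Hence $\chi^\eps_{m,w}\to\chi^0_{m,w}$ in $L^1(\Delta)$. Moreover the $L^1$-norms are bounded, uniformly in $\eps$, by $e^{-c|w|^2}$ times a fixed polynomial in $|m|+|w|$.

Integrating by parts in $u'$, we see that the fiber integrals of the two exponentials against the coefficients of $\phi$ are at most $C_k(1+|m_*|)^{-k}e^{C_k|w|}$, for every $k$. By dominated convergence, the limit in \eqref{eqlimit} equals $\sum_w\sum_m\int\alpha^0_{m,w}\wedge\phi$, and the sum over $m$ may be taken before integrating over $\Delta$. For $\eps=0$ we have $f=u-\Pi w$ and $\wt f=\bar f$. Poisson summation on each fiber gives
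\[
\sum_me^S=e^{\pi t(w\cdot\bar f-\bar w\cdot f)}\sum_me^{2\pi\ii\im(m\cdot\bar f)}=\sum_{w'\in\Lambda^g}q^{\deg(w,w')}\,\delta(u'-\Omega w+w')\,.
\]
The torus $T$ has volume one and $\phi$ is $T$-invariant. So the pairing of $\delta(u'-\Omega w+w')\vol(df,d\bar f)$ with $\phi$ is the integral of $\sigma^*\phi$ over the sheet $(w,w')$ of $\mathcal L$.

Finally, $u'$ is bounded on the support of $\phi$. For given $w$ and a given base point, only boundedly many $w'$ contribute, and \eqref{eqdegree} gives $|q|^{\deg(w,w')}\le e^{C|w|-2\pi yY[w]}$. The estimate above with $\eps=0$ then shows that the sum over the sheets converges absolutely. Grouping the sheets by degree proves \eqref{eqlimit}.\qed

\subsection{Proof of Proposition \ref{propconverse}}\label{secproofconverse}

Let $L=\Z+\Z t$. Below, $\lambda=at+b$ denotes a primitive vector of $L$, and $z_\lambda=\lambda/\bar\lambda$. We turn the hypothesis into the positive definiteness of a function on the circle, and then test this function against characters.

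\subsubsection{A positive definite function}

By \eqref{eqgenusone}, the hypothesis says that $b_k=(-4\pi y)^k\,\mathfrak d^k\wh E_2(t)/k!$ is nonnegative for all $k\ge0$. For $|v|<1$ put $t'=(t-\bar tv)/(1-v)$. Then
\[
\Phi(v):=\sum_{k\ge0}b_kv^k=\frac{E_2(t')}{(1-v)^2}-\frac3{\pi y(1-v)}\,.
\]
This is the usual expansion at a point \cite[Section 5.1]{Zag}. Indeed, induction on $k$ gives $b_k=\sum_l\binom{k+1}{k-l}(2\ii y)^l\,\partial_t^l\wh E_2(t)/l!$. One then applies Taylor's formula to $E_2(t')-\frac{6\ii}{\pi(t'-\bar t)}$, with $t'-t=2\ii yv/(1-v)$.

On the standard fundamental domain, $\wh E_2(\tau)=1+O(1/\im\tau)$. By modularity, $E_2(t')=(at'+b)^{-2}+O(1/\im t')$ for a primitive pair $(a,b)$ that minimizes $|at'+b|$. We have $at'+b=(\lambda-\bar\lambda v)/(1-v)$ and $\im t'=y(1-|v|^2)/|1-v|^2$. So
\[
\Phi(v)=(\lambda-\bar\lambda v)^{-2}+O\big((1-|v|)^{-1}\big)
\]
for a $\lambda$ that minimizes $|\lambda-\bar\lambda v|$. Put $v=\rho z$ with $|z|=1$. Then $|\lambda-\bar\lambda v|=|\lambda|\,|z_\lambda-\rho z|\ge|\lambda|(1-\rho)$. For fixed $\lambda$, this stays away from zero as $\rho\to1$, unless $z=z_\lambda$. Hence
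\[
\beta(z):=\lim_{\rho\to1}(1-\rho)^2z\,\Phi(\rho z)=
\begin{cases}|\lambda|^{-2}&\text{if }z=z_\lambda\text{ for some }\lambda\,,\\0&\text{otherwise}\,.\end{cases}
\]
Since all $b_k\ge0$, the function $\beta$ is a pointwise limit of positive definite functions. So it is positive definite on the circle, regarded as a discrete group.

In particular $\beta(\bar z)=\beta(z)$. Taking $z=t/\bar t$, we see that the line through $\bar t$ contains a vector of $L$ of length $|t|$. So $\bar t\in L$, which means that
\[
t+\bar t\in\Z\,.
\]

\subsubsection{Averages of characters}

Let $\mathcal G\subset\Q(\ii y)^\times$ be the group generated by the $z_\lambda$. If $y$ is algebraic, let $\mathrm{ht}$ be the logarithmic Weil height on $\mathcal G$. If $y$ is transcendental, let $\mathrm{ht}$ be the pull-back of the Weil height under the homomorphism $\mathcal G\to\Q(\ii)^\times$ given by $\ii y\mapsto\ii$. In both cases $\mathrm{ht}(z_\lambda)$ is the height of the image of $(a:b)\in\mathbb P^1(\Q)$ under a fixed M\"obius transformation. So $\mathrm{ht}(z_\lambda)=\log|\lambda|+O(1)$.

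By the product formula, $\mathrm{ht}$ is a positive combination of the functions $\big|\log|\cdot|_{\mathfrak p}\big|$, where $\mathfrak p$ runs over the places. The function $e^{-|x|}$ is positive definite on $\mathbb R$. So $e^{-s\,\mathrm{ht}}$ is positive definite on $\mathcal G$ for $s>0$. The product $\beta e^{-s\,\mathrm{ht}}$ is then positive definite and summable, and its Fourier transform is nonnegative. In other words, let $\mathbb P_s$ be the probability measure on primitive vectors that is proportional to $|\lambda|^{-2}e^{-s\,\mathrm{ht}(z_\lambda)}$. Then
\begin{equation}\label{eqcharacter}
\int\chi(z_\lambda)\,d\mathbb P_s(\lambda)\ge0\qquad\text{for every unitary character }\chi\text{ of }\mathcal G\,.
\end{equation}
The weights are $|\lambda|^{-2-s}(1+O(s))$. The standard count of primitive vectors in sectors and in residue classes therefore gives two facts as $s\to0$. The points $z_\lambda$ become equidistributed on the circle. And for a prime $\ell$, the probability that $\ell\mid a$ tends to $1/(\ell+1)$.

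\subsubsection{Rationality and integrality of the norm}

Suppose that $y^2\notin\Q$. Then there is an embedding $\varsigma:\Q(\ii y)\to\C$ with $\varsigma(\ii y)=\ii y'$ and $y'\ne\pm y$. One computes
\[
\varsigma(z_\lambda)=M(z_\lambda)\,,\qquad M(z)=\frac{z+\kappa}{1+\kappa z}\,,\qquad\kappa=\frac{y-y'}{y+y'}\ne0,\pm1\,.
\]
On the circle, $F=M/|M|$ is continuous except at no more than two points, and neither of them is $\pm1$. We have $F(1)=1$ and $F(-1)=-1$. Apply \eqref{eqcharacter} to $\chi(z)=z^{-k}\varsigma(z)/|\varsigma(z)|$ and let $s\to0$. We find that all Fourier coefficients $F_k$ of $F$ are nonnegative. Fej\'er's theorem at $z=1$ gives $\sum F_k=1$, and Parseval's identity gives $\sum F_k^2=1$. So $F(z)=z^k$ for some $k$, and $k$ is odd. It follows that
\[
z^{2k}=F(z)^2=\frac{(z+\kappa)(z+\bar\kappa)}{(1+\kappa z)(1+\bar\kappa z)}
\]
as rational functions. This is impossible, because the right side is finite and nonzero at $z=0$. Hence $y^2\in\Q$, and $K=\Q(t)$ is an imaginary quadratic field. The map $\lambda\mapsto z_\lambda$ identifies $K^\times/\Q^\times$ with $\mathcal G$.

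Now suppose that a prime $\ell$ divides the denominator of $t\bar t$. Since $t+\bar t\in\Z$, the trace and the norm of $t^{-1}$ lie in $\ell\Z_{(\ell)}$. So $R=\Z_{(\ell)}+\Z_{(\ell)}t^{-1}$ is a ring, and $a+bt^{-1}$ is a unit of $R$ exactly when $\ell\nmid a$. The class of $t$ in $K^\times/\Q^\times R^\times$ is nontrivial, because $t^{-1}$ is not a rational multiple of a unit. It has order two, because $\bar t/t=-1+(t+\bar t)t^{-1}$ is a unit. Choose a character $\chi$ of this quotient with $\chi(t)=-1$. If $\ell\nmid a$, then $\lambda=t(a+bt^{-1})$ has $\chi(\lambda)=-1$. As $s\to0$, the upper limit of the left side of \eqref{eqcharacter} is therefore at most
\[
-\frac\ell{\ell+1}+\frac1{\ell+1}<0\,.
\]
This contradiction shows that $t\bar t\in\Z$.\qed

\begin{appendices}
\section{Proofs of the local lemmas}\label{secappendix}

\subsection{Proof of Lemma \ref{lemperiods}}

We use the classical expansion of the period matrix at a stable curve; see \cite[Chapter III]{Fay}, and \cite{HN} for several nodes. It says the following. Suppose that the vanishing cycles lie in the span of the $A$-cycles. Then the normalized differentials extend to a frame of the Hodge bundle, and the period matrix is $\sum_e\frac{\log z_e}{2\pi\ii}\nu_e\nu_e^T$ plus a holomorphic matrix.

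Attach a fixed smooth rational curve to $(C,x)$ at $x_1,\dots,x_n$, and give it two further marked points for stability. This defines a map $\Mb_{g,n}\to\Mb_{N,2}$, under which the dual Hodge bundle pulls back to $V$. The first homology of a nearby smooth curve surjects onto $H_1(C,x;\Z)$, and the kernel is spanned by the $n$ new vanishing cycles. Let $A_{g+1},\dots,A_N$ be the basis of the kernel dual to $B_{g+1},\dots,B_N$. Lift the adapted marking, and correct the lifts by elements of the kernel to obtain a symplectic basis. All vanishing cycles are orthogonal to $A_1,\dots,A_N$, so they lie in the span of these cycles. Up to sign, the vectors of the new nodes are the $\nu_i$, and $\nu_i'=0$.

Apply the expansion to the $N\times N$ period matrix $\wt\Omega$. Pairing with the normalized differentials gives the coordinates $u$, which proves (i). The first $g$ columns of $\wt\Omega$ have no logarithmic terms at the new nodes, and they restrict to $\Pi$. This proves the first part of (ii). Thus $Y=\frac1{2\pi}\sum_e\log|z_e|^{-1}\,\nu_e'(\nu_e')^T+Y_0$ with $Y_0$ continuous. At the center of $\Delta$, the form $Y_0$ is positive definite on the common kernel of the $\nu_e'$, where it is the Hodge metric of the normalization. The inequality in (ii) follows after shrinking $\Delta$.

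Let $z_i$ be the smoothing coordinate of the $i$-th new node. Along $\Mb_{g,n}$, the normal bundle of $\{z_i=0\}$ is the tangent line at $x_i$. Fix a Hermitian metric on it, and put $\rho_i=\|\partial/\partial z_i\|^2$. Then $\Psi_i=dd^c\log\rho_i$ represents $\psi_i$. Define
\[
h=\lim_{z_1,\dots,z_n\to0}\Big(\im\wt\Omega+\frac1{4\pi}\sum_{i=1}^n\log(\rho_i|z_i|^2)\,\nu_i\nu_i^T\Big)\,.
\]
Here $\im\wt\Omega$ is the Hodge metric, and $\pm\nu_i$ is the period over the $i$-th new vanishing cycle. So $h$ is independent of the chart and of the marking. The expansion of $\wt\Omega$ gives (iii).\qed

\subsection{Proof of Lemma \ref{lemflat}}

The map $s\mapsto s\exp(-1/|s|^2)$ is a smooth homeomorphism of $\C$, and a diffeomorphism away from $0$. It remains to check that the transition maps are smooth. A second defining function of a branch has the form $\wt z=vz$, with $v$ a holomorphic unit. The corresponding coordinate is $\wt s=\rho\,s\,v/|v|$, where $\rho>0$ solves
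\[
|s|^2\log(\rho/|v|)=\rho^{-2}-1\,.
\]
At $s=0$ this equation has the simple root $\rho=1$. By the implicit function theorem, $\rho$ is a smooth function of $|s|^2$ and $|v|$ near $s=0$. Holomorphic functions, including $v$, are smooth in the new coordinates. So the transition maps are smooth.\qed
\end{appendices}

\end{document}
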